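\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Po}{Po}

\title{Regularity and depth of edge ideals of Erd\H os--R\'enyi random graphs:\\ beyond the subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Banerjee and Yogeshwaran proved laws of large numbers for the regularity, depth and projective dimension of the edge ideal $I\subset S$ of $G(n,\lambda/n)$ when $\lambda\le1$, and asked about larger average degrees. We show that over every field, the regularity and the depth of $S/I$ are both asymptotic to $\log(np)/\log(1/(1-p))$ whenever $np\to\infty$ and $1-p=n^{-o(1)}$. For large fixed $\lambda$, this determines both invariants up to a factor that tends to one as $\lambda\to\infty$. We also obtain exact supercritical limits: a closed formula for the regularity when $\lambda\le2.011\ldots$, and a fixed point formula for the depth and projective dimension when $\lambda\le3/2$. Existence of the limits for larger fixed $\lambda$ remains open. The main tool is a vanishing theorem for the homology of random independence complexes that holds in every characteristic. For $1-p=n^{-\alpha}$, it extends a depth formula of Dochtermann and Newman from $\mathbb Q$ to all fields, and proves Kahle's bouquet of spheres conjecture for all non-critical exponents.
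\end{abstract}

\section{Introduction}

The edge ideal of a graph is generated by the quadratic monomials corresponding to its edges. Its regularity and projective dimension measure the height and the width of its Betti table. For forests they have simple combinatorial descriptions. For general graphs they depend on the homology of exponentially many simplicial complexes, and on the ground field.

Erman and Yang \cite{EY} began the study of these invariants for random graphs. Precise results are known at the two ends of the range of $p$. Banerjee and Yogeshwaran \cite[Theorem 1.3]{BY} proved laws of large numbers for $p=\lambda/n$ with $\lambda\le1$, where almost all vertices lie in small tree components. They left the case $\lambda>1$ as an open problem. Dochtermann and Newman \cite{DN} treated $1-p=n^{-\alpha}$, where the Krull dimension is bounded. They found the regularity over every field and the depth over $\mathbb Q$.

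In this article we determine the first order behaviour of these invariants between the two ends, as soon as the average degree is large (Theorem \ref{t:large}). We also compute exact limits on an interval of supercritical $\lambda$ (Theorem \ref{t:sparse}), and remove the restriction on the field from the result of \cite{DN} (Theorem \ref{t:dense}). The results are stated and compared with the literature below. Section \ref{s:prelim} collects the preliminaries, and Section \ref{s:proofs} proves the three theorems in order.

\subsection{Our Results}

Fix a field $\Bbbk$. For a finite simple graph $G$, let $S=\Bbbk[x_v:v\in V(G)]$ and $I(G)=(x_ux_v:uv\in E(G))$. We write
\[
r(G)=\reg S/I(G),\qquad D(G)=\depth S/I(G).
\]
Thus $\reg I(G)=r(G)+1$ if $G$ has an edge, and $\pd S/I(G)=|V(G)|-D(G)$. Every statement about depth is therefore also one about projective dimension. For the random graph $G(n,p)$ with $0<p<1$, we set
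\[
q=1-p,\qquad d=np,\qquad L=\log d,\qquad h=\frac{L}{\log(1/q)}.
\]
We say that an event holds w.h.p.\ if its probability tends to one as $n\to\infty$.

\subsubsection{Algebraic invariants for large average degree}

\begin{theorem}\label{t:large}
For every $\varepsilon\in(0,1)$ there is a constant $C$, independent of the field, with the following property. If $np\ge C$ and $h\ge C$, then with probability at least $1-n^{-2}$,
\[
|r(G(n,p))-h|\le\varepsilon h\qquad\text{and}\qquad|D(G(n,p))-h|\le\varepsilon h .
\]
In particular, $r/h\to1$ and $D/h\to1$ a.s.\ whenever $np\to\infty$ and $1-p=n^{-o(1)}$. For $p=\lambda/n$, a.s.\ all limit points of $r/n$ and $D/n$ are $(1+o(1))\frac{\log\lambda}{\lambda}$, where $o(1)$ refers to $\lambda\to\infty$.
\end{theorem}

\begin{remark}
For large $\lambda$, the lower bound on $r/n$ in \cite{BY} is exponentially small in $\lambda$, while the upper bound tends to $1/2$. For $p\le0.99$, the lower bound $r\ge(1-\varepsilon)h$ w.h.p.\ already follows from the asymptotics of the induced matching number, due to Cooley, Dragani\'c, Kang and Sudakov \cite{CDKS}. The upper bound on $D$ comes from the greedy independent set. The substance of the theorem is the upper bound on $r$ and the lower bound on $D$. When $np\to\infty$ and $p\le0.99$, the Krull dimension is w.h.p.\ $(2+o(1))h$ (see \cite{Fr,CDKS}), so the depth and the regularity are both asymptotically half the dimension.
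\end{remark}

We comment on the proof. Sharp vanishing results for the homology of random flag complexes \cite{K14,DN} use Garland's method, which needs characteristic zero. Nerve arguments \cite{K09} work over all fields but lose a factor of two in the degree. We show instead that a new random vertex kills a definite fraction of the expected homology. To do this we split its neighbourhood into many small pieces, and regard each piece as the neighbourhood of an auxiliary ``light'' vertex. This gives a differential inequality for the expected Betti numbers of a random graph with two types of vertices. For the regularity, we combine Kahle's reduction to strongly connected cycles \cite{K09} with a forbidden configuration of independent sets, of the kind used by Rahman and Vir\'ag \cite{RV} and Wein \cite{We}.

\subsubsection{Exact limits in the sparse regime}

Let $y_*=0.625\ldots$ be the positive root of $y(e^y-1)+y^3e^y=1$, and put
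\[
\lambda_*=y_*\exp(y_*e^{y_*})=2.011\ldots.
\]

\begin{theorem}\label{t:sparse}
Let $G_n=G(n,\lambda/n)$.
\begin{enumerate}
\item Let $0<\lambda\le\lambda_*$. Define $y>0$ by $y\exp(ye^y)=\lambda$ and set $x=y(e^y-1)$. Then
\[
\frac{r(G_n)}n\to\frac{2x+x^2-y^2}{2\lambda}\quad\text{a.s.}
\]
\item For $0<\mu\le3/2$ there is a unique pair, consisting of a number $y>0$ and the law of an integer-valued random variable $T=T_\mu$, such that
\begin{equation}\label{e:rde}
y=\mu e^{-y-\mu\PP(T\ge1)},\qquad T\overset{d}{=}\Po(y)-\sum_{i=1}^{\Po(\mu)}(T^{(i)}-1)_+ .
\end{equation}
Here the $T^{(i)}$ are copies of $T$, and all variables on the right are independent. For $0<\lambda\le3/2$,
\[
\frac{D(G_n)}n\to\frac1\lambda\int_0^\lambda\frac{\E T_\mu}{\mu}\,d\mu\quad\text{a.s.}
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The limits do not depend on the field. For $\lambda\le1$, part (1) evaluates in closed form the Galton--Watson expectation in \cite[Theorem 1.3]{BY}.
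\end{remark}

Additivity over components, the basis of the proof in \cite{BY}, gives no information on the giant component. We show that the effect of deleting one vertex lies between two quantities computed from a bounded neighbourhood of that vertex, whatever the rest of the graph is. We then prove that the two bounds meet on the Galton--Watson tree. This scheme is familiar for matchings and independent sets \cite{KS,GNS}, and the device of deleting neighbours one at a time also appears in \cite{Wz}.

\subsubsection{Bounded Krull dimension}

Let $\Ind G$ be the simplicial complex of independent sets of $G$. Then $\Ind G(n,p)$ has the law of the clique complex of $G(n,1-p)$.

\begin{theorem}\label{t:dense}
Fix an integer $j\ge1$ and $\frac1{j+1}<\alpha<\frac1j$, and let $G=G(n,1-n^{-\alpha})$.
\begin{enumerate}
\item For every field, $D(G)=j+1$ w.h.p.
\item W.h.p.\ $\widetilde H_i(\Ind G;\Z)=0$ for all $i<j$. If $j\ge3$, then w.h.p.\ $\Ind G$ is homotopy equivalent to a wedge of $j$-spheres.
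\end{enumerate}
\end{theorem}

\begin{remark}
Dochtermann and Newman \cite{DN} proved that w.h.p.\ $j/2\le D(G)\le j+1$ over any field, and $D(G)=j+1$ over $\mathbb Q$. The vanishing in (2) is due to Kahle \cite{K14} for rational coefficients, and to DeMarco, Hamm and Kahn \cite{DHK} for $H_1$ with coefficients in $\mathbb F_2$. The last assertion is Kahle's bouquet of spheres conjecture \cite{K14}, in the form stated in \cite{DN}.
\end{remark}

\noindent\textbf{Questions for further research.} We do not prove that $r/n$ converges for fixed $\lambda>\lambda_*$, or that $D/n$ converges for fixed $\lambda>3/2$. This part of the problem in \cite{BY} remains open. The constant $\lambda_*$ is where the fixed point of our recursion loses linear stability, as happens at $\lambda=e$ in \cite{KS}. The constant $3/2$ is not optimized. It would also be interesting to know whether, for some $\lambda$, the regularity exceeds the induced matching number by a quantity of order $n$.

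\section{Preliminaries}\label{s:prelim}

\subsection{Independence complexes}

We write $N(v)$ and $N[v]$ for open and closed neighbourhoods, and $G[W]$ for an induced subgraph. It is convenient to index homology by the number of vertices in a face:
\[
\cH_k(G)=\widetilde H_{k-1}(\Ind G;\Bbbk),\qquad b_k(G)=\dim\cH_k(G).
\]
Thus $b_0(G)$ is $1$ if $G$ has no vertices and $0$ otherwise. The deletion and the link of a vertex give the exact sequence
\begin{equation}\label{e:les}
\cH_k(G-N[v])\to\cH_k(G-v)\to\cH_k(G)\to\cH_{k-1}(G-N[v]),
\end{equation}
whose first two maps are induced by inclusion. It also holds over $\Z$.

\begin{lemma}\label{l:cover}
Let $H_0=H$, and let $H_i$ be obtained from $H_{i-1}$ by adding a vertex $v_i$ with arbitrary neighbours, for $1\le i\le m$. The cokernel of $\bigoplus_i\cH_k(H-N(v_i))\to\cH_k(H)$ has dimension at most
\[
b_k(H_m)+\sum_{j<i}b_{k-1}\big(H_{j-1}-N(v_i)-N(v_j)\big).
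\]
\end{lemma}

\begin{proof}
Let $U_i$ be the image of the direct sum in $\cH_k(H_i)$. By \eqref{e:les}, the kernel of
\[
\cH_k(H_{i-1})/U_{i-1}\to\cH_k(H_i)/U_i
\]
is the image of $\cH_k(H_{i-1}-N(v_i))$. Since $\cH_k(H-N(v_i))$ maps into $U_{i-1}$, this kernel is a quotient of the cokernel of $\cH_k(H-N(v_i))\to\cH_k(H_{i-1}-N(v_i))$. The second graph is obtained from the first by adding those $v_j$, $j<i$, that are not adjacent to $v_i$. By \eqref{e:les}, adding $v_j$ increases the dimension of the cokernel by at most $b_{k-1}(H_{j-1}-N(v_i)-N(v_j))$. Now sum over $i$.
\end{proof}

\subsection{Edge ideals}

Hochster's formulas \cite{MS} give
\begin{align}
r(G)&=\max\{k: b_k(G[W])\ne0\text{ for some }W\subseteq V(G)\},\label{e:hr}\\
D(G)&=\min\{|F|+k: F\text{ independent},\ b_k(G-N[F])\ne0\}.\label{e:hd}
\end{align}
The following facts are standard. The edge deletion argument for (a) is from Meshulam \cite{Me}.

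\begin{lemma}\label{l:basic}
Let $v$ have neighbours $u_1,\dots,u_m$. Put $G_i=G-\{v,u_1,\dots,u_{i-1}\}$ and $G_i'=G_i-N[u_i]$.
\begin{enumerate}
\item[(a)] $b_k(G)\le\sum_ib_{k-1}(G_i')$.
\item[(b)] We have $r(G-v)\le r(G)\le\max\{r(G-v),r(G-N[v])+1\}$, and for every neighbour $u$ of $v$,
\[
1+r(G-N[u]-N[v])\le r(G)\le\max\{r(G-v),\,1+\max_ir(G_i')\}.
\]
\item[(c)] We have $\min\{D(G-v),D(G-N[v])+1\}\le D(G)\le D(G-N[v])+1$, and
\[
D(G-v)\ge\min\{D(G),D(G-N[v])\},\qquad D(G)\ge1+\min\{D(G-v),\min_iD(G_i')\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For an edge $e=uv$, put $G''=G-N[u]-N[v]$. The relative chain complex of $(\Ind(G-e),\Ind G)$ is that of $\Ind G''$ shifted by two, so $b_k(G)\le b_k(G-e)+b_{k-1}(G'')$. The sequence
\[
0\to \big(S/(I(G-e):x_ux_v)\big)(-2)\to S/I(G-e)\to S/I(G)\to0
\]
gives $r(G)\le\max\{r(G-e),r(G'')+1\}$ and $D(G)\ge\min\{D(G-e),D(G'')+1\}$. Delete the edges $vu_m,\dots,vu_1$ in turn. At the end $v$ is isolated, so the complex is a cone, the regularity is $r(G-v)$ and the depth is $D(G-v)+1$. This proves the three inequalities involving $G_i'$.

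The lower bounds on $r(G)$ follow from \eqref{e:hr}, since adding a disjoint edge suspends the independence complex. The upper bound on $D(G)$ follows from \eqref{e:hd}. The remaining inequalities come from
$0\to (S/(I(G):x_v))(-1)\to S/I(G)\to S/(I(G),x_v)\to0$.
\end{proof}

By induction, (b) gives $r(G)\le|V(G)|/2$.

\subsection{Erd\H os--R\'enyi random graphs}

We use three known facts. First, for $G_n=G(n,\lambda/n)$ with any $\lambda>0$, \cite[Theorem 1.3(1)]{BY} states that
\begin{equation}\label{e:conc}
\frac{r(G_n)-\E r(G_n)}n\to0,\qquad\frac{D(G_n)-\E D(G_n)}n\to0\qquad\text{a.s.}
\end{equation}
Second, if $m\to\infty$ and $mp\to\mu$, then the ball of fixed radius about a given vertex of $G(m,p)$ converges in law to the corresponding ball in the Galton--Watson tree $GW(\mu)$ with $\Po(\mu)$ offspring \cite{Bo}. Third, we use the Mecke formula \cite{LP}. It computes the expectation of a sum over tuples of distinct points of a Poisson process by inserting the points into the process and integrating against the intensity.

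\section{Proofs}\label{s:proofs}

Notation introduced in a subsection is local to it.

\subsection{Proof of Theorem \ref{t:large}}

The lower bounds come from the following proposition, which makes no assumption on $h$.

\begin{proposition}\label{p:van}
For every $\varepsilon\in(0,1)$ there is $d_0$ such that, for every field and all $n,p$ with $np\ge d_0$, each of the following events has probability at most $\exp(-L^3/(2p))$ for $G=G(n,p)$:
\begin{enumerate}
\item[(i)] $D(G)\le(1-\varepsilon)h$;
\item[(ii)] $r(G)\le(1-\varepsilon)h$, and $G$ has no independent set of size greater than $4L/p$.
\end{enumerate}
\end{proposition}

Throughout its proof, $d$ is large in terms of $\varepsilon$. Put
\[
s=\lceil2/\varepsilon\rceil,\qquad K=\lfloor(1-\varepsilon)h\rfloor\le L/p,\qquad\Lambda=L^3/p .
\]
For $z=(x,t)\in[0,\infty)^2$, let $\Gamma(z)$ be a random graph with $\Po(x)$ \emph{heavy} vertices and, independently, $\Po(t)$ \emph{light} vertices. Edges are independent. Two vertices are non-adjacent with probability $q$ if both are heavy, $q^{1/s}$ if exactly one is heavy, and $q^{1/s^2}$ if both are light. Set
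\[
\beta_k(z)=\E b_k(\Gamma(z)),\qquad\Pi(x,t)=(q^{1/s}x,\,q^{1/s^2}t).
\]
Since $b_k(G)\le2^{|V(G)|}$, the function $\beta_k$ is finite and smooth.

By \emph{thinning} a graph we mean passing to the non-neighbours of a new light vertex. This turns $\Gamma(z)$ into $\Gamma(\Pi z)$. The probabilities are chosen so that passing to the non-neighbours of a new heavy vertex has the same law as thinning $s$ times.

\begin{lemma}\label{l:diff}
For $k\ge1$ and $R>0$,
\begin{equation}\label{e:diff}
\partial_x\beta_k(z)\le\beta_{k-1}(\Pi^sz)-R^{-s}\Big(\beta_k(z)-\sum_{j=0}^{s-1}R^j\mathcal E(\Pi^jz)\Big)_+,
\end{equation}
where
\[
\mathcal E(z)=\beta_k(z+(0,R))+\int_0^R(R-\tau)\,\beta_{k-1}\big(\Pi^2(z+(0,\tau))\big)\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $\Gamma(z)=\Gamma_0\supseteq\Gamma_1\supseteq\dots\supseteq\Gamma_s$ be successive thinnings. Let $\rho_j$ be the expected rank of $\cH_k(\Gamma_j)\to\cH_k(\Gamma_0)$, so that $\rho_0=\beta_k(z)$. The derivative $\partial_x\beta_k$ is the expected change in $b_k$ when a heavy vertex is added. Hence \eqref{e:les} gives
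\[
\partial_x\beta_k(z)\le\beta_{k-1}(\Pi^sz)-\rho_s .
\]
Now add light vertices $v_1,v_2,\dots$ to $\Gamma_j$ at the times of a unit rate Poisson process on $[0,R]$, and apply Lemma \ref{l:cover} with $H=\Gamma_j$. By the Mecke formula, the cokernel in that lemma has expected dimension at most $\mathcal E(\Pi^jz)$. The rank of $\cH_k(\Gamma_j)\to\cH_k(\Gamma_0)$ is at most the dimension of this cokernel plus the sum of the ranks of the maps $\cH_k(\Gamma_j-N(v_i))\to\cH_k(\Gamma_0)$. Given $\Gamma_0$, $\Gamma_j$ and the arrival times, each $\Gamma_j-N(v_i)$ is distributed as $\Gamma_{j+1}$. Therefore
\[
\rho_j\le R\rho_{j+1}+\mathcal E(\Pi^jz).
\]
Iterate this for $0\le j<s$, and use $\rho_s\ge0$.
\end{proof}

We next construct a function that dominates $\beta_k$. For $0\le k\le K$, put
\[
\theta_k=\tfrac14q^{(s+1)k/s^2},\qquad R_k=3L^3/\theta_k,\qquad\delta_k=\tfrac12R_k^{-s}.
\]
Since $(1+1/s)(1-\varepsilon)\le1-\varepsilon/2$, we have
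\begin{equation}\label{e:par}
R_k^s\le(12L^3)^sd^{1-\varepsilon/2}\le\frac d{4L^3},\qquad\text{and hence}\qquad\delta_kn\ge2\Lambda .
\end{equation}
Define
\[
\Psi_k(x,t)=\theta_kt+\max\{\theta_kt,\min\{\delta_kx,\Lambda\}\},\qquad
B_k(x,t)=d^{3k}\exp\big(xd^{-3}-\Psi_k(x,t)\big).
\]
The function $\Psi_k$ is non-decreasing in each variable, and
\begin{equation}\label{e:psi}
\Psi_k(qz)\ge q\Psi_k(z),\qquad\Psi_k(z+(0,R_k))\ge\Psi_k(z)+3L^3,\qquad\Psi_{k-1}(\Pi^{s+1}z)=\Psi_k(z).
\end{equation}

\begin{lemma}\label{l:super}
For $0\le k\le K$, we have $\beta_k\le B_k$ on $[0,n]\times[0,\infty)$.
\end{lemma}

\begin{proof}
We have $\beta_0(x,t)=e^{-x-t}\le B_0(x,t)$. Let $k\ge1$ and assume the result for $k-1$. By \eqref{e:psi},
\begin{equation}\label{e:ind}
\beta_{k-1}(z')\le d^{-3}B_k(z)\quad\text{if $z'=(x',t')\ge\Pi^{s+1}z$ coordinatewise and $x'\le x$.}
\end{equation}

\emph{The boundary $x=0$.} Put $a=q^{1/s^2}$. Realize the vertices of $\Gamma(0,t)$ as a unit rate Poisson process on $[0,t]$. Apply Lemma \ref{l:basic}(a) to the first vertex, with its neighbours in increasing order. If that vertex is at $t-w$, its expected degree is $(1-a)w$. Given a neighbour $u_i$, each other point survives in $G_i'$ independently, with probability $a^2$ or $a$. So $G_i'$ is distributed as $\Gamma(0,t')$ for some $t'\ge a^2w$. Also $\theta_{k-1}a^2\ge\theta_k/a\ge\theta_k(2-a)$. The Mecke formula gives
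\begin{align*}
\beta_k(0,t)&\le d^{3k-3}\int_0^te^{-(t-w)}(1-a)w\,e^{-2\theta_k(2-a)w}\,dw\\
&\le\frac{d^{3k-3}}{2\theta_k}\int_0^te^{-(t-w)-2\theta_kw}\,dw
\le\frac{d^{3k-3}}{\theta_k}e^{-2\theta_kt}\le B_k(0,t).
\end{align*}

\emph{The interior.} Let $M$ be the supremum of $\beta_k/B_k$ on $[0,n]\times[0,\infty)$. By \eqref{e:diff} and \eqref{e:ind}, $\partial_x\beta_k\le d^{-3}B_k$. Moreover $B_k(x,t)e^{2\theta_kt}$ is bounded above and away from zero on this strip. Together with the boundary estimate, this shows that $M<\infty$.

Suppose that $M>1$, and put $M'=\max\{1,M/2\}$. We claim that $\partial_x(\beta_k/B_k)\le0$ at every point $z$ where $\beta_k\ge M'B_k$ and the derivative exists. Since $\beta_k/B_k$ is continuous and piecewise smooth in $x$, and is at most $1$ at $x=0$, this gives $M\le M'$, a contradiction.

If $\partial_x\Psi_k(z)=0$, the claim follows from $\partial_x\beta_k\le d^{-3}B_k\le d^{-3}\beta_k$. Otherwise $\partial_x\Psi_k(z)=\delta_k$ and $\theta_kt\le\delta_kx\le\Lambda$, so $\Psi_k(z)\le2\Lambda$. Take $R=R_k$. For $j<s$ we have $\Pi^jz\ge qz$, and \eqref{e:psi} gives
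\[
\Psi_k(\Pi^jz+(0,R))\ge\Psi_k(z)-2p\Lambda+3L^3=\Psi_k(z)+L^3 .
\]
This bounds the first term of $\mathcal E(\Pi^jz)$. Since $j+2\le s+1$, \eqref{e:ind} bounds the second. We obtain
\[
\mathcal E(\Pi^jz)\le\big(Me^{-L^3}+R^2d^{-3}\big)B_k(z).
\]
As $R^s\le d$, it follows that
\[
\sum_{j<s}R^j\mathcal E(\Pi^jz)\le s\big(dMe^{-L^3}+d^{-1}\big)B_k(z)\le\tfrac14MB_k(z)\le\tfrac12\beta_k(z).
\]
Now \eqref{e:diff} and \eqref{e:ind} give $\partial_x\beta_k\le(d^{-3}-\delta_k)\beta_k$. Since $\partial_xB_k=(d^{-3}-\delta_k)B_k$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:van}]
Let $G=\Gamma(n,0)$. Conditioned on having $n$ vertices, it is $G(n,p)$. This event has probability at least $1/(e\sqrt n)$, and
\begin{equation}\label{e:logn}
\log n=L+\log(1/p)\le L/p .
\end{equation}
So it suffices to bound the probabilities of (i) and (ii) for $G$ by $\exp(-\Lambda+O(L^2/p))$.

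(i) If $j+k\le K$, then $\delta_kq^jn\ge\delta_{j+k}n\ge\Lambda$. By \eqref{e:hd}, the Mecke formula and Lemma \ref{l:super},
\[
\PP(D(G)\le K)\le\sum_{j+k\le K}\frac{n^j}{j!}\beta_k(q^jn,0)\le d^Ke^{1/p}\cdot2d^{3K}e^{1/p-\Lambda}=e^{-\Lambda+O(L^2/p)} .
\]

(ii) Let $G_\xi$ be obtained by retaining each vertex of $G$ independently with probability $\xi$. Taking Euler characteristics gives
\[
f(\xi):=\sum_{F\in\Ind G}(-\xi)^{|F|}=\sum_k(-1)^k\,\E[b_k(G_\xi)\mid G].
\]
On the event (ii), $f$ has degree at most $N=\lfloor4L/p\rfloor$, and only terms with $k\le K$ occur on the right. Use Lagrange interpolation at $\xi_i=\frac12+\frac i{2N}$, $0\le i\le N$. The coefficient of $f(\xi_i)$ in $f(0)$ has absolute value at most $(2N)^N/(i!(N-i)!)\le(4e)^N$. So on this event
\[
1=f(0)\le(4e)^N\sum_{i=0}^N\sum_{k\le K}\E[b_k(G_{\xi_i})\mid G].
\]
By \eqref{e:par} and Lemma \ref{l:super}, $\beta_k(\xi_in,0)\le d^{3k}e^{1/p-\Lambda}$. Markov's inequality completes the proof.
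\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
We have $\frac12\min\{L,h\}\le ph\le L$. Hence, for any $c=c(\varepsilon)>0$, taking $C$ large ensures that
\[
\binom nu\le\Big(\frac{ed}{pu}\Big)^u\le d^u\quad\text{for }u\ge ch,\qquad\text{and}\qquad d^{-ch}\le n^{-10}.
\]
The second inequality uses \eqref{e:logn}. Every exceptional event below will have probability at most $n^{-10}$. Write $G=G(n,p)$, and recall that $q^h=1/d$.

\emph{Lower bounds.} The expected number of independent sets of size $N=\lfloor4h\rfloor$ is at most $d^Nq^{N(N-1)/2}\le d^{-N/2}$. So Proposition \ref{p:van} gives both lower bounds.

\emph{Upper bound on the depth.} By \eqref{e:hd}, $D(G)$ is at most the size of any maximal independent set. Build one greedily, examining the vertices in order. Let $j=\lceil(1+\varepsilon/2)h\rceil$ and $u=\lceil\varepsilon h/4\rceil$. Once $j$ vertices have been chosen, each unexamined vertex is non-adjacent to all of them with probability $q^j$, independently. So the probability that $u$ more are chosen is at most $d^uq^{ju}\le d^{-\varepsilon u/2}$. Outside this event, $D(G)\le j+u\le(1+\varepsilon)h$.

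\emph{Upper bound on the regularity.} Now put
\[
\eta=\varepsilon/8,\quad T=\lceil4/(\varepsilon\eta)\rceil,\quad t=\lceil T/\eta\rceil,\quad
k=\lceil(1+\varepsilon)h\rceil,\quad u=\lceil\eta k\rceil,\quad m=\lceil2(1+\eta)h\rceil .
\]
We exclude two configurations.

The first is a sequence $F_0,\dots,F_T$ of independent $k$-sets in which each $F_i$, $i\ge1$, has exactly $u$ vertices outside $F_0\cup\dots\cup F_{i-1}$. Each such $F_i$ requires $u(k-u)$ new non-edges, and $k-u\ge(1+\varepsilon/2)h$. The expected number of these sequences is therefore at most
\[
d^k\big(2^{Tk}d^uq^{u(k-u)}\big)^T\le2^{T^2k}d^{k-\varepsilon uT/2}\le d^{-k/2}.
\]
The second is a set of $m$ vertices spanning at most $tm$ edges. Since $1\le mp\le3L$, the expected number of these sets is at most
\[
d^mq^{\binom m2-tm}\sum_{i\le tm}\frac{(m^2p)^i}{i!}\le\big(ed(3L)^tq^{(m-1)/2-t}\big)^m\le d^{-\eta m/4}.
\]
Assume that neither configuration occurs. We first show that
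\begin{equation}\label{e:small}
r(G[U])<k-u\qquad\text{whenever }|U|\le Tk .
\end{equation}
Start with $G[U]$. While the current graph has a vertex $v$ of degree at least $t$, Lemma \ref{l:basic}(b) lets us either delete $v$ without lowering $r$, or delete $N[v]$ and lower $r$ by at most one. The second option is used at most $Tk/t\le\eta k$ times. The final graph has maximum degree less than $t$, hence fewer than $m$ vertices. Thus $r(G[U])\le\eta k+m/2<k-u$.

Next we show that $\cH_k(G[W])=0$ for every $W$. Call two $k$-sets adjacent if they share $k-1$ vertices. Every cycle is a sum of cycles whose supports are connected under this relation, so let $\zeta$ be such a cycle in $\Ind G[W]$. Choose faces $F_0,F_1,\dots$ in its support, each after the first having exactly $u$ new vertices, for as long as possible. Their union $U\subseteq W$ has at most $Tk$ vertices. The number of vertices outside $U$ is zero for $F_0$, changes by at most one between adjacent faces, and never equals $u$ on the support. So every face of $\zeta$ has fewer than $u$ vertices outside $U$.

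Write $\zeta=\sum_FF*\zeta_F$, where $F\subseteq W\setminus U$ and $\zeta_F$ is a chain of $\Ind G[U\setminus N(F)]$. If $F$ is maximal with $\zeta_F\ne0$, then $\zeta_F$ is a cycle whose faces have $k-|F|>k-u$ vertices. By \eqref{e:small} and \eqref{e:hr}, $\zeta_F=\partial\omega$ in $\Ind G[U\setminus N(F)]$. Subtracting $\pm\partial(F*\omega)$ from $\zeta$ removes the term indexed by $F$, and otherwise changes only terms indexed by proper subsets of $F$. Repeating this shows that $\zeta$ is a boundary.

Deleting a vertex lowers $r$ by at most one. So if $r(G)\ge k$, some induced subgraph would have $r$ exactly $k$, which we have just excluded. Hence $r(G)\le k-1\le(1+\varepsilon)h$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sparse}}

For a vertex $v$ of a finite graph $G$, define the following functions of $(G,v)$:
\[
A=r(G)-r(G-v),\qquad Z=\1[r(G-v)=r(G-N[v])],\qquad F=\1[r(G)=r(G-N[v])].
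\]
By Lemma \ref{l:basic}(b), $A\in\{0,1\}$ and $Z=A+F$. For the depth, define
\begin{gather*}
a=D(G)-D(G-v),\qquad T=D(G-v)-D(G-N[v]),\\
P=\1[a=1],\qquad M=\1[T\ge1],\qquad B=(T-1)_+,\qquad Q=\1[a+T=1].
\end{gather*}
By Lemma \ref{l:basic}(c), $a=1-T$ if $T\ge1$, $a\in\{0,1\}$ if $T=0$, and $a=0$ if $T<0$. Hence
\[
a=P-B,\qquad Q=P+M .
\]

On a locally finite rooted tree we define lower and upper bounds for these quantities, in stages. At stage $0$, every indicator has bounds $0$ and $1$, while $B^-=0$, $B^+=\infty$ and $T^\pm=\pm\infty$. The bounds at a vertex at stage $t+1$ are computed from the bounds at its children $i$ at stage $t$:
\begin{equation}\label{e:recr}
Z^\pm=\prod_i(1-A_i^\mp),\qquad F^\pm=\prod_i(1-Z_i^\mp),\qquad A^\pm=Z^\pm\max_iF_i^\pm,
\end{equation}
\begin{equation}\label{e:recd}
\begin{gathered}
T^\pm=\sum_i(P_i^\pm-B_i^\mp),\qquad M^\pm=\1[T^\pm\ge1],\qquad B^\pm=(T^\pm-1)_+,\\
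P^\pm=\prod_i(1-Q_i^\mp),\qquad Q^\pm=\max\Big\{M^\pm,\prod_i(1-M_i^\mp)\Big\}.
\end{gathered}
\end{equation}
An empty maximum is $0$.

\begin{lemma}\label{l:local}
Suppose that the ball of radius $t$ about $v$ induces a tree in $G$. Then each of $A,Z,F,T,M,B,P,Q$ at $(G,v)$ lies between its bounds at stage $t$ at the root of that tree.
\end{lemma}

\begin{proof}
We use induction on $t$ and the notation of Lemma \ref{l:basic}. The bounds at stage $t-1$ for a child $u$ apply to $u$ in every graph obtained from $G-v$ by deleting other neighbours of $v$. Let $G^u$ be the one in which all the other neighbours are deleted.

Telescoping shows that $Z=\prod_i(1-A(G_i,u_i))$, which gives the bounds on $Z$.

If all $Z(G_i,u_i)$ vanish, then so do all $A(G_i,u_i)$ and $F(G_i,u_i)$. In that case $Z=1$, and $r(G_i')<r(G-v)$ for all $i$. Lemma \ref{l:basic}(b) then gives $A=0$, so $F=1$. If instead $Z(G^u,u)=1$ for some $u$, then $r(G)\ge1+r(G^u-N[u])=1+r(G-N[v])$, so $F=0$. This gives the bounds on $F$.

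If $A=1$, then $Z=1$, and Lemma \ref{l:basic}(b) gives an $i$ with $r(G_i')\ge r(G-v)$. For this $i$ we have $F(G_i,u_i)=1$. Conversely, if $Z=1$ and $F(G^u,u)=1$, then $r(G)\ge1+r(G^u)\ge1+r(G-N[v])=1+r(G-v)$. This gives the bounds on $A$.

Telescoping also gives $T=\sum_ia(G_i,u_i)$, and hence the bounds on $T$, $M$ and $B$.

If all $Q(G_i,u_i)$ vanish, then so do all $a(G_i,u_i)$, and $D(G_i')\ge D(G_i)=D(G-v)$. The last inequality of Lemma \ref{l:basic}(c) then gives $P=1$. If instead $Q(G-v,u)=1$ for some neighbour $u$, then $D(G)\le D(G-N[u])+1=D(G-v)$, so $P=0$. This gives the bounds on $P$.

Finally, suppose that all $M(G_i,u_i)$ vanish. Then $a(G_i,u_i)=Q(G_i,u_i)$ for all $i$, so either $T\ge1$ or $P=1$. In both cases $Q=1$. Conversely, if $Q=1$ and $M=0$, then $P=1$, so $M(G-v,u)=0$ for every neighbour $u$. This gives the bounds on $Q$.
\end{proof}

The intervals between the bounds are nested, and are finite from stage $2$ on. So they stabilize at each vertex. From now on the superscripts $\pm$ refer to their final values at the root of $GW(\lambda)$. These satisfy \eqref{e:recr} and \eqref{e:recd}, with a $\Po(\lambda)$ number of independent copies on the right.

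The recursions give $A^\pm\le Z^\pm$ and $M^\pm\le Q^\pm$. Applying this to the children gives $F^\pm\le Z^\pm$ and $P^\pm\le Q^\pm$. Applying that to the children in turn gives
\begin{equation}\label{e:excl}
A^\pm F^\mp=0,\qquad P^\pm M^\mp=0 .
\end{equation}
On a finite tree, induction on the height shows that the upper and lower bounds agree. So in the next two lemmas we may assume $\lambda>1$ when proving that they agree.

\begin{lemma}\label{l:reg}
If $\lambda\le\lambda_*$, then $A^+=A^-$ a.s., and $\lambda\E A^\pm$ is the number $x$ of Theorem \ref{t:sparse}(1).
\end{lemma}

\begin{proof}
Consider the following functions of $x>0$:
\[
z=\lambda e^{-x},\quad y=\lambda e^{-z},\quad g=1-e^{-y},\quad\psi=\log(x/g),\quad\gamma=\frac{xg'}g=\frac{xzy}{e^y-1}.
\]
Since $\lambda<2.02$, we have $\gamma\le xze^{-y/2}$ and $xz\le\lambda/e<3/4$. In particular $\psi'=(1-\gamma)/x>0$. Put $x^\pm=\lambda\E A^\pm$. Poisson thinning, \eqref{e:recr} and \eqref{e:excl} give $\lambda\E Z^\mp=z(x^\pm)$, $\lambda\E F^\pm=y(x^\pm)$ and
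\begin{equation}\label{e:cycle}
x^\pm=z(x^\mp)g(x^\pm),\qquad\text{that is,}\qquad\psi(x^\pm)+x^\mp=\log\lambda .
\end{equation}
The equation $\psi(x)+x=\log\lambda$ has a unique solution $x_0$, and substitution shows that it is the number in the theorem. At $x_0$ we have $x+\gamma=y(e^y-1)+y^3e^y$. So the hypothesis $\lambda\le\lambda_*$ says that $\psi'(x_0)\ge1$. It remains to prove $x^+=x^-$ for $\lambda>1$.

\emph{Step 1: $x^+<1.2$.} We have $y\ge\lambda e^{-\lambda}>0.267$, so $g>0.23$. By \eqref{e:cycle}, the function $\Phi=\lambda e^{-0.23z}g/x$ is at least $1$ at $x^+$. It is decreasing, because $x\Phi'/\Phi=0.23xz+\gamma-1<0$. At $x=1.2$ we have $z<1$, so $\Phi(1.2)$ increases with $\lambda$. For $\lambda=2.02$ it is less than $0.98$.

\emph{Step 2: $\gamma<1/2$ on $(0,1.2]$.} Let $f=\log(xz)-y/2\ge\log\gamma$. Its derivative in $\log\lambda$ is $1-y(1-z)/2>0$, so we may take $\lambda=2.02$. Then $f'=1/x-1-yz/2$ and $f''=-x^{-2}+yz(1-z)/2<0$. Since $f(0.73)<-0.72$ and $|f'(0.73)|<0.01$, we get $f<-0.71<-\log2$.

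\emph{Step 3: $w=(\psi')^{-1/2}$ is strictly concave on $(0,1.2]$.} Put $\omega=\gamma/(1-\gamma)<1$ and $J=g''/g'=z-yz-1$. Using $\gamma'=\gamma((1-\gamma)/x+J)$ and $J'=-J-1-yz^2$, we compute
\[
4x^2w''/w=-(1-\gamma)^2+2\omega x\Big(3J+x\big((1+\tfrac32\omega)J^2+J'\big)\Big).
\]
So it suffices to show that $xE\le1/8$, where $E=3J+x(\frac52J^2-J-1-yz^2)$.
\begin{itemize}
\item If $J>0$, then $z>1$ and $yz^2>1/4$. Also $J\le1.5e^{-x}-1$, so $x<\log1.5$ and $J\le0.5-1.2x$ by convexity. Hence $xE\le1.5x-4.6x^2<1/8$.
\item If $-1\le J\le0$, then $E\le3J+x(\frac52J^2-J-1)$. This is convex in $J$ and non-positive at $J=0$ and $J=-1$.
\item If $J<-1$, write $J=-1-\xi$ with $\xi=z(y-1)>0$. Since $z\ge0.3\lambda$, we have $1<y\le\lambda e^{-0.3\lambda}<1.11$. This forces $\lambda>1.5$, $0.45<z<1$ and $\xi\le0.11z$. Hence $E\le4.2\xi+3\xi^2-1.2yz^2<0$.
\end{itemize}

\emph{Step 4.} Suppose that $x^-<x^+$. By \eqref{e:cycle}, both $U=x^+-x_0$ and $V=x_0-x^-$ are positive. Put $c=w'(x_0)$. Since $w(x_0)\le1$, Step 3 gives $w(x)<1+c(x-x_0)$ for $x\ne x_0$ in $[x^-,x^+]$. Integrating $\psi'=w^{-2}$, we find
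\[
V=\psi(x^+)-\psi(x_0)>\frac U{1+cU},\qquad U=\psi(x_0)-\psi(x^-)>\frac V{1-cV}.
\]
These say that $1/V<1/U+c$ and $1/U<1/V-c$, a contradiction.
\end{proof}

\begin{lemma}\label{l:depth}
If $\lambda\le3/2$, then the upper and lower bounds in \eqref{e:recd} agree a.s.
\end{lemma}

\begin{proof}
Put $y^\pm=\lambda\E P^\pm$, $m^\pm=\lambda\E M^\pm$ and $w^\pm=\lambda e^{-m^\mp-y^\pm}$. By \eqref{e:excl}, $T^\pm$ is a $\Po(y^\pm)$ variable minus the independent sum $\sum_iB_i^\mp$. Moreover $Q^\pm-M^\pm=1$ exactly when no child has $M^\mp=1$ or $P^\pm=1$. Therefore
\begin{equation}\label{e:yq}
\lambda\E Q^\pm=m^\pm+w^\pm,\qquad y^\mp=\lambda e^{-\lambda\E Q^\pm}.
\end{equation}

\emph{Step 1: $y^+\le0.66$.} As $1<\lambda\le3/2$, we have $y^-\ge\lambda e^{-\lambda}>1/3$, so $1-e^{-y^-}>0.28$. Also $M^-=1$ if some child has $P^-=1$ and all children have $B^+=0$. If $y^+\le Y$, it follows that
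\begin{align*}
\E Q^-&\ge(1-e^{-y^-})e^{-\lambda\PP(T^+\ge2)}+e^{-y^-}e^{-\lambda\PP(T^+\ge1)}\\
&\ge\phi(Y):=0.28\,e^{-1.5(1-(1+Y)e^{-Y})}+0.72\,e^{-1.5(1-e^{-Y})} .
\end{align*}
We have $\phi(1.5)>0.368$, $\phi(0.87)>0.503$ and $\phi(0.71)>0.556$. For $c\le2/3$, \eqref{e:yq} shows that $\E Q^-\ge c$ implies $y^+\le1.5e^{-1.5c}$. Starting from $Y=1.5$, we obtain in turn $y^+\le0.87$, $y^+\le0.71$ and $y^+\le0.66$.

\emph{Step 2: contraction.} Put
\[
\pi=y^+-y^-,\qquad\nu=m^+-m^-,\qquad\beta=\lambda\E(B^+-B^-),\qquad\sigma=e^{-y^-}-e^{-y^+}\le\pi .
\]
For $\tau\in[0,1]$ let $y_\tau=y^-+\tau\pi$. Let $X_\tau$ be a $\Po(y_\tau)$ variable, minus $\Po(\tau\lambda)$ copies of $B^-$, minus $\Po((1-\tau)\lambda)$ copies of $B^+$, all independent. Then $X_0$ and $X_1$ have the laws of $T^-$ and $T^+$. For Lipschitz $f$,
\[
\frac d{d\tau}\E f(X_\tau)=\pi\,\E[f(X_\tau+1)-f(X_\tau)]+\lambda\,\E[f(X_\tau-B^-)-f(X_\tau-B^+)],
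\]
where $(B^-,B^+)$ is independent of $X_\tau$. By Step 1,
\[
\PP(X_\tau=0)\le e^{-y_\tau},\qquad\max_{j\ge1}\PP(X_\tau=j)\le y_\tau e^{-y_\tau}\le0.342,\qquad\PP(X_\tau\ge2)\le0.143 .
\]
Taking $f(x)=\1[x\ge1]$ and $f(x)=(x-1)_+$ on the integers, and integrating, gives
\[
\nu\le1.5(\sigma+0.342\beta),\qquad\beta\le1.5(\pi-\sigma+0.143\beta).
\]
Hence $\beta\le1.91(\pi-\sigma)$ and $\nu\le\pi+\sigma/2$. It follows that
\[
w^+-w^-=w^+(1-e^{-(\nu-\pi)})\le0.75\,e^{-y^+}\sigma .
\]
Let $\chi=\log(y^+/y^-)$. Then $\pi\le y^+\chi$ and $\sigma\le y^+e^{-y^+}\chi$. By \eqref{e:yq},
\[
\chi=\nu+w^+-w^-\le\big(y^++0.5\,y^+e^{-y^+}+0.75\,y^+e^{-2y^+}\big)\chi\le(0.66+0.171+0.138)\chi .
\]
So $\chi=0$. Then $\pi=\beta=\nu=0$, and all the bounds agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sparse}]
By \eqref{e:conc}, it suffices to treat expectations. Adding the vertices one at a time gives
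\[
\E r(G_n)=\sum_{m=1}^n\E A(G(m,\lambda/n),m),\qquad\E D(G_n)=\sum_{m=1}^n\E a(G(m,\lambda/n),m).
\]
Suppose that $\lambda m/n\to\mu\in(0,\lambda]$. By local convergence and Lemmas \ref{l:local}--\ref{l:depth}, the increments converge in law to their values on $GW(\mu)$. Their expectations converge too, because $0\le A\le1$ and $-\deg v\le a\le1$. By dominated convergence, the two sums divided by $n$ tend to the averages of these expectations over $\mu\in(0,\lambda]$.

(1) The limit is $\lambda^{-1}\int_0^\lambda x(\mu)\,d\mu/\mu$. Parametrize by $y$, with $z=ye^y$, $\mu=ye^z$ and $x=z-y$. Then
\[
x\,\frac{d\mu}\mu=(z-y)\Big(\frac{dy}y+dz\Big)=d\Big(z-y+\frac{z^2}2-yz\Big)=d\Big(x+\frac{x^2-y^2}2\Big),
\]
which gives the stated formula.

(2) On $GW(\mu)$ we have $Q=P+M$, so $y=\mu\E P$ and $T$ solve \eqref{e:rde}. Also $\E a=\E T/\mu$, which gives the stated integral.

For uniqueness, take any solution of \eqref{e:rde}. Define a random state that has $P=1$ and $M=B=0$ with probability $y/\mu$; has $P=0$, $M=1$ and $B=j$ with probability $\PP(T=j+1)$ for each $j\ge0$; and has $P=M=B=0$ otherwise. This is possible because $y/\mu\le e^{-y}$ and $\PP(T\ge1)\le1-e^{-y}$. Set $Q=P+M$. By \eqref{e:rde}, this law is invariant under \eqref{e:recd} with the superscripts removed. Place independent copies at generation $t$ and run that recursion. By monotonicity, the values at the root lie between the bounds at stage $t$. Letting $t\to\infty$ identifies the solution.
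\end{proof}

\subsection{Proof of Theorem \ref{t:dense}}

\begin{proof}[Proof of Theorem \ref{t:dense}]
Here $q=n^{-\alpha}$ and $h\to1/\alpha$. Fix $\varepsilon>0$ with $(1-\varepsilon)/\alpha>j$. Proposition \ref{p:van}(i) gives $D(G)\ge j+1$ w.h.p. The upper bound of \cite{DN} then proves (1).

For (2), we pass from fields to $\Z$ by counting primes, an idea of Hoffman, Kahle and Paquette \cite{HKP}. Call a probability negligible if it is $n^{-\omega(1)}$. We prove the following by induction on $0\le k\le j$: for every fixed $c>0$, uniformly in $cnq^{j-k}\le m\le n$, the probability that $\cH_k(G(m,p);\Z)\ne0$ is negligible. The case $k=0$ is trivial.

For $m$ in this range we have $\log(mp)/\log(1/q)\ge k+1/\alpha-j-o(1)$. By Proposition \ref{p:van}(i) and \eqref{e:hd}, the corresponding statement therefore holds over every field, uniformly in the field.

Split the vertices of $H=G(m,p)$ into sets $V_1,V_2$ of size at least $m/3$, and put $Y_i=\cH_k(H[V_i];\Z)$. Add the vertices of $V_2$ to $H[V_1]$ one at a time. Outside an event of negligible probability, each has at least $mq/6$ non-neighbours among the vertices already present. Given this set of non-neighbours, the graph on it is an Erd\H os--R\'enyi graph with the same $p$. By induction and \eqref{e:les}, the map $Y_1\to\cH_k(H;\Z)$ is onto, except with negligible probability. The same holds for $Y_2$.

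By the result over $\mathbb Q$, the group $Y_1$ is finite except with negligible probability. The relevant boundary matrix has rank at most $n^k$, and each column has $k+1$ non-zero entries, all $\pm1$. Hadamard's inequality then gives $|Y_1|\le(k+1)^{n^k/2}$, so $|Y_1|$ has $O(n^k)$ prime divisors. For each prime $\ell$, the result over $\mathbb F_\ell$ shows that $Y_2\otimes\mathbb F_\ell\ne0$ has negligible probability, uniformly in $\ell$. Since $Y_1$ and $Y_2$ are independent, except with negligible probability we have $Y_2\otimes\mathbb F_\ell=0$ for every prime $\ell$ dividing $|Y_1|$. Any common quotient of $Y_1$ and $Y_2$ is then zero. This completes the induction, and taking $m=n$ proves the first assertion of (2).

Finally, for $\alpha<1/3$ the complex $\Ind G$ is w.h.p.\ simply connected \cite{K09}. For $\alpha>1/(j+1)$ it w.h.p.\ collapses onto a complex of dimension at most $j$ \cite{Ma}. If $j\ge3$, both results apply, and the Hurewicz theorem shows that this complex is $(j-1)$-connected. It is therefore homotopy equivalent to a wedge of $j$-spheres.
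\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BY} A.~Banerjee and D.~Yogeshwaran. Edge ideals of Erd\H os--R\'enyi random graphs: linear resolution, unmixedness and regularity. arXiv:2007.08869.
\bibitem{Bo} C.~Bordenave. Lecture notes on random graphs and probabilistic combinatorial optimization, 2016.
\bibitem{CDKS} O.~Cooley, N.~Dragani\'c, M.~Kang and B.~Sudakov. Large induced matchings in random graphs. \emph{SIAM J. Discrete Math.} 35, 2021. arXiv:2004.03359.
\bibitem{DHK} B.~DeMarco, A.~Hamm and J.~Kahn. On the triangle space of a random graph. \emph{J. Comb.} 4, 2013.
\bibitem{DN} A.~Dochtermann and A.~Newman. Random subcomplexes and Betti numbers of random edge ideals. arXiv:2104.12882.
\bibitem{EY} D.~Erman and J.~Yang. Random flag complexes and asymptotic syzygies. \emph{Algebra Number Theory} 12, 2018.
\bibitem{Fr} A.~Frieze. On the independence number of random graphs. \emph{Discrete Math.} 81, 1990.
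\bibitem{GNS} D.~Gamarnik, T.~Nowicki and G.~Swirszcz. Maximum weight independent sets and matchings in sparse random graphs. Exact results using the local weak convergence method. \emph{Random Structures Algorithms} 28, 2006.
\bibitem{HKP} C.~Hoffman, M.~Kahle and E.~Paquette. The threshold for integer homology in random $d$-complexes. \emph{Discrete Comput. Geom.} 57, 2017.
\bibitem{K09} M.~Kahle. Topology of random clique complexes. \emph{Discrete Math.} 309, 2009.
\bibitem{K14} M.~Kahle. Sharp vanishing thresholds for cohomology of random flag complexes. \emph{Ann. of Math.} 179, 2014.
\bibitem{KS} R.~Karp and M.~Sipser. Maximum matchings in sparse random graphs. \emph{Proc. 22nd FOCS}, 1981.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{Ma} G.~Malen. Collapsibility of random clique complexes. \emph{Discrete Math.} 346, 2023.
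\bibitem{Me} R.~Meshulam. Domination numbers and homology. \emph{J. Combin. Theory Ser. A} 102, 2003.
\bibitem{MS} E.~Miller and B.~Sturmfels. \emph{Combinatorial Commutative Algebra}. Springer, 2005.
\bibitem{RV} M.~Rahman and B.~Vir\'ag. Local algorithms for independent sets are half-optimal. \emph{Ann. Probab.} 45, 2017.
\bibitem{We} A.~S.~Wein. Optimal low-degree hardness of maximum independent set. \emph{Math. Stat. Learn.} 4, 2021.
\bibitem{Wz} D.~Weitz. Counting independent sets up to the tree threshold. \emph{Proc. 38th STOC}, 2006.
\end{thebibliography}

\end{document}
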